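# Linear perimeter growth for an open dense set of simply connected vortex patches

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Euler equation in the plane, we give a condition on the energy and angular impulse of a smooth simply connected vortex patch that forces its perimeter to grow at least linearly for all time. The condition requires neither symmetry nor closeness to a steady state, and it holds on an $L^1$-open and dense set of patches. Near the disc we prove a second criterion with a sharp threshold. It implies that star-shaped perturbations of the Rankine vortex of arbitrarily small amplitude can filament forever.

## 1. Introduction

A *patch* is a bounded domain $\Omega_0\subset\mathbb R^2$ whose boundary is a $C^\infty$ Jordan curve. The Euler solution with initial vorticity $\mathbf 1_{\Omega_0}$ is $\mathbf 1_{\Omega_t}$, where $\Omega_t=X_t(\Omega_0)$ and $X_t$ is the flow of
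$$u=\nabla^\perp\psi,\qquad \psi(x,t)=\frac1{2\pi}\int_{\Omega_t}\log|x-y|\,dy,\qquad x^\perp=(-x_2,x_1).$$
By Chemin [5] and Bertozzi–Constantin [2], $\partial\Omega_t$ stays smooth and $u$ is Lipschitz in $x$, locally uniformly in $t$. Simulations such as Dritschel's [9] show the boundary developing ever longer filaments. The problem is to decide for which patches this continues for all time.

Let $x_\Omega$ be the centroid of $\Omega$ and let $r_\Omega=\sqrt{|\Omega|/\pi}$. These are conserved, as are the normalized impulse and logarithmic energy
$$I=\frac1{|\Omega|}\int_\Omega\frac{|x-x_\Omega|^2}{r_\Omega^2}\,dx,\qquad E=\frac1{|\Omega|^2}\iint_{\Omega\times\Omega}\log\frac{|x-y|}{r_\Omega}\,dx\,dy.$$
Discs minimize both, with $I=\frac12$ and $E=-\frac14$. Define the growth rate
$$\Lambda(\Omega_0)=\liminf_{t\to\infty}\frac{\operatorname{Per}(\Omega_t)}{r_{\Omega_0}\,t}.$$
By the isoperimetric inequality, $\Lambda>0$ if and only if $\operatorname{Per}(\Omega_t)\ge c(1+t)$ for some $c>0$ and all $t\ge0$.

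### Previous results

- Choi and Jeong [6] proved perimeter growth on long but finite time intervals.
- Drivas, Elgindi and Jeong [10] gave the first single-signed patch solution in the plane with linear perimeter growth for all time. Their set is not simply connected, and they asked about the simply connected case.
- Brownfield [3] constructed a simply connected example. It is a three-fold symmetric disc with three very long thin arms. His proof needs rotational symmetry, large impulse, and energy very close to that of the disc.

To my knowledge, [3] is the strongest previous result. Both infinite-time constructions rest on the stability of the disc. Generic small-scale creation is known for smooth vorticity (Alazard–Said [1]), but that result does not concern patch boundaries.

### New results

**Theorem 1 (a criterion in the large).** *For every $\kappa\in(0,\frac14)$ there is $I_\kappa>1$ such that every patch with*
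$$I\ge I_\kappa\qquad\text{and}\qquad E\le\kappa\log I$$
*satisfies $\Lambda\ge(\log I)/I$.*

**Theorem 2 (genericity).** *In the space of all patches, with the metric $|\Omega\triangle\Omega'|$, the set $\{\Lambda>0\}$ contains an open dense set.*

In particular, the patches whose perimeter stays bounded form a nowhere dense set. The perturbations used for density have long thin arms. Near the disc, long arms are unnecessary.

**Theorem 3 (a sharp threshold near the disc).** *Let $\Omega_0$ be a patch other than a disc, and put $\delta=I-\frac12$ and $\varepsilon=E+\frac14$. Then, with a universal constant $C$,*
$$\Lambda\ge\frac12-\frac\varepsilon\delta-C\delta^{1/8}.$$
*If $\Omega_0$ has $m$-fold rotational symmetry with $m\ge2$, then $\frac12$ can be replaced by $1-\frac1m$.*

**Corollary 4.** *For every $\eta>0$ there is a smooth positive $2\pi$-periodic function $\rho$ with $\|\rho-1\|_\infty<\eta$ such that the patch $\{r<\rho(\theta)\}$ has $\Lambda>0$.*

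Kirchhoff's ellipses rotate rigidly, so they have $\Lambda=0$. For semi-axes $a$ and $1/a$, the classical values are $I=(a^2+a^{-2})/4$ and $E=\log\frac{a+a^{-1}}2-\frac14$. Thus $\varepsilon=\frac12\log(1+\delta)$, and the constant $\frac12$ in Theorem 3 is optimal. Long ellipses show that Theorem 1 fails for $\kappa\ge\frac12$. We do not decide the range $\frac14\le\kappa<\frac12$, and we make no claim about $C^1$-small perturbations.

### Method

Our argument shares its use of conserved quantities and area bounds with Denisov's proof of superlinear gradient growth on the torus [8]. There, following Kiselev and Nazarov, two conserved quantities are played against each other to control the large-scale geometry for all time. A material region is then followed in time steps of fixed length and cut afresh along straight lines after each step. Growth comes from adding up the resulting area bounds.

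We track the winding of boundary particles about the patch, also in time steps. Our cuts are rays from extreme points of the patch, and the area bound shows that some boundary particle winds slowly. Large impulse and outward rays were already used in this way by Brownfield [3]. Deriving length from differences in winding goes back to [10].

The main new step is to find a boundary particle that winds quickly, with no reference flow to compare with. It has three ingredients:

1. a maximum principle for an action (Lemma 7);
2. a positivity formula for the winding rate, obtained from Melnikov's curvature identity [13] (Lemma 8);
3. a displacement bound valid for every fluid particle (Lemma 9).

### Conventions

By translation and scaling, we assume $|\Omega_0|=\pi$ and $x_{\Omega_0}=0$. Write
$$a\wedge b=a^\perp\cdot b,\qquad X_{s,t}=X_t\circ X_s^{-1},\qquad R(t)=\max_{\overline{\Omega_t}}|x|\ge\sqrt I.$$
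Constants $c,C,C_1,C_2$ are positive and universal, and other dependence is indicated. We often use the rearrangement bound
$$\int_A\frac{dy}{|x-y|}\le2\sqrt{\pi|A|}.\tag{1}$$
In particular, $|u|\le1$.

## 2. Winding and action

Define
$$k(x,t)=\frac1{2\pi}\int_{\Omega_t}\frac{(x-y)\wedge(u(x)-u(y))}{|x-y|^2}\,dy=|u(x)|^2-\frac1{2\pi}\int_{\Omega_t}\frac{(x-y)\wedge u(y)}{|x-y|^2}\,dy\tag{2}$$
and
$$f=k+\psi-\tfrac12\,x\wedge u.$$
The first integrand in (2) is the angular velocity of the particle at $x$ about the particle at $y$. The function $k$ is continuous and $|k|\le2$. Also $k\to0$ as $|x|\to\infty$, locally uniformly in time.

For a Lipschitz curve $\gamma$, Fubini's theorem gives
$$\int_\gamma u\cdot dx=\frac1{2\pi}\int_{\Omega_t}\Delta_\gamma\arg(\cdot-y)\,dy,\tag{3}$$
where $\Delta_\gamma$ denotes the increment along $\gamma$. Consequently,
$$\Big|\int_\gamma u\cdot dx\Big|\le\begin{cases}\pi&\text{if $\gamma$ is a Jordan curve},\\ \pi&\text{if $\gamma$ is an arc of a circle enclosing $\Omega_t$},\\ \pi/2&\text{if $\gamma$ is a segment}.\end{cases}\tag{4}$$

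**Lemma 5.** *Let $\gamma_t$ be a Lipschitz arc transported by the flow, running from $x(t)$ to $x'(t)$. Then*
$$\frac d{dt}\int_{\gamma_t}u\cdot dx=k(x')-k(x),\qquad \frac d{dt}\int_{\gamma_t}\big(u-\tfrac12x^\perp\big)\cdot dx=f(x')-f(x).$$

*Proof.* In (3), let $y$ move with the flow. For $y\notin\gamma_t$, the derivative of $\Delta_{\gamma_t}\arg(\cdot-y)$ is the difference of the angular velocities of the endpoints about $y$. These are bounded by the Lipschitz constant of $u$, so we may integrate in $y$. This gives the first identity.

Let $z(p,t)$ be a material parametrization of $\gamma_t$. Integrating by parts and using $u\wedge z_p=-\partial_p\psi(z)$, we get
$$\frac d{dt}\int\tfrac12z\wedge z_p\,dp=\Big[\tfrac12z\wedge u\Big]_x^{x'}+\int u\wedge z_p\,dp=\Big[\tfrac12z\wedge u-\psi\Big]_x^{x'}.$$
Subtracting gives the second identity. ∎

Parametrize $\partial\Omega_0$ counterclockwise by $a(p)$, $0\le p\le1$, and put
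$$K_0(a(p))=\int_{a([0,p])}u(\cdot,0)\cdot dx-\pi p.$$
This is a continuous function on $\partial\Omega_0$, because the total circulation is $\pi$. Define the *winding* of a boundary particle by
$$K(a,t)=K_0(a)+\int_0^tk(X_\tau a,\tau)\,d\tau,\qquad a\in\partial\Omega_0.$$
If $\beta$ is the counterclockwise arc of $\partial\Omega_0$ from $a$ to $a'$, Lemma 5 gives
$$\Big|K(a',t)-K(a,t)-\int_{X_t\beta}u\cdot dx\Big|\le\pi.\tag{5}$$
Applying this to both arcs between a minimum point and a maximum point of $K(\cdot,t)$ yields
$$\|u(\cdot,t)\|_\infty\operatorname{Per}(\Omega_t)\ge2\big(\max K(\cdot,t)-\min K(\cdot,t)-\pi\big).\tag{6}$$

An *outer ray of $a\in\partial\Omega_0$ at time $t$* is a ray $\{X_ta+re:r\ge0\}$, where $|e|=1$ and $X_ta$ maximizes $x\cdot e$ over $\overline{\Omega_t}$. It meets $\overline{\Omega_t}$ only at its initial point.

**Lemma 6 (cutting).** *Let $s\le t$. Let $\mathcal R$ be an outer ray of $a$ at time $s$, and $\mathcal R'$ an outer ray of $a'$ at time $t$. For $b\in\mathcal R$ put $N_b=\int_s^tk(X_{s,\tau}b,\tau)\,d\tau$. Then*
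$$|K(a',t)-K(a,s)-N|\le4\pi,$$
*where $N=0$ if $X_{s,t}\mathcal R\cap\mathcal R'=\emptyset$, and otherwise $N=N_b$ for some $b\in\mathcal R$. In particular, $N=0$ if $s=t$.*

*Proof.* Put $x=X_sa$. For $b\in\mathcal R$, Lemma 5 gives
$$\int_{X_{s,t}[x,b]}u(\cdot,t)\cdot dx=\int_{[x,b]}u(\cdot,s)\cdot dx+N_b-K(a,t)+K(a,s).$$
Let $\gamma_b$ run from $X_{s,t}b$ back along $X_{s,t}\mathcal R$ to $X_ta$, and then counterclockwise along $\partial\Omega_t$ to $X_ta'$. This is a simple arc. By (4) and (5),
$$\Big|K(a',t)-K(a,s)-N_b-\int_{\gamma_b}u\cdot dx\Big|\le\tfrac32\pi.\tag{7}$$

Suppose that $X_{s,t}\mathcal R$ meets $\mathcal R'$, and let $b$ be the first point of $\mathcal R$ whose image lies on $\mathcal R'$. If $b=x$, then $a=a'$ and the claim follows from the definition of $K$. Otherwise a segment of $\mathcal R'$ closes $\gamma_b$ to a Jordan curve. Then $|\int_{\gamma_b}u\cdot dx|\le\frac32\pi$ by (4), and (7) gives the claim.

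Suppose that they are disjoint. Take a disc $B(0,M)\supset\overline{\Omega_t}$, and let $b$ be the first point of $\mathcal R$ with $|X_{s,t}b|=M$. A segment of $\mathcal R'$ and an arc of $\partial B(0,M)$ close $\gamma_b$ to a Jordan curve. Hence $|\int_{\gamma_b}u\cdot dx|\le\frac52\pi$. As $M\to\infty$ we have $|b|\to\infty$ and $N_b\to0$, so (7) again gives the claim. ∎

For each $t$, choose $b_t\in\partial\Omega_0$ with $|X_tb_t|=R(t)$. The outward radial ray from $X_tb_t$ is an outer ray of $b_t$.

**Lemma 7 (a boundary particle of small action).** *The mean of $f$ over $\Omega_t$ is*
$$\bar f(t)=\bar k(t)+\tfrac12E-\tfrac18,\tag{8}$$
*where $\bar k$ is the mean of $k$. For every $t>0$ there is $a\in\partial\Omega_0$ such that*
$$\int_0^tf(X_\tau a,\tau)\,d\tau\le\int_0^t\bar f(\tau)\,d\tau+C(\Omega_0).$$

*Proof.* The mean of $\psi$ is $E/2$. By symmetrization,
$$\int_{\Omega_t}x\wedge u\,dx=\frac1{2\pi}\iint_{\Omega_t^2}\frac{x\cdot(x-y)}{|x-y|^2}\,dx\,dy=\frac\pi4.$$
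This proves (8).

The field $u-\frac12x^\perp$ has zero curl and zero divergence in the simply connected domain $\Omega_t$. It therefore equals $\nabla\phi_t$ for a harmonic function $\phi_t\in C^1(\overline{\Omega_t})$ of mean zero. Apply Lemma 5 to an arc in $\overline{\Omega_0}$ from $b$ to $a$, integrate in time, and average over $b\in\Omega_0$. The result is
$$\phi_t(X_ta)-\phi_0(a)=\int_0^t\big(f(X_\tau a,\tau)-\bar f(\tau)\big)\,d\tau.$$
By the minimum principle, $\phi_t(X_ta)\le0$ for some $a\in\partial\Omega_0$. Take $C(\Omega_0)=\max|\phi_0|$. ∎

## 3. Positivity of the winding rate

Put
$$\Psi(x,t)=\frac1{2\pi}\int_{\Omega_t}\log_+|x-y|\,dy.$$
Then $\Psi\ge0$ and $\psi\ge\Psi-\frac14$.

**Lemma 8.** *We have $k=\frac12|u|^2+q$, where*
$$q(x,t)=\frac1{4\pi^2}\iint_{\Omega_t^2}\frac{\sin^2\alpha}{|y-z|^2}\,dy\,dz\ge0$$
*and $\alpha$ is the angle between $y-x$ and $z-x$. For $0<\eta<1$ and $\sigma\ge1$, at every point,*
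$$(1-\eta)\Psi+\sigma q\ge\frac{(1-\eta)^2}8\log\sigma-C_\eta.\tag{9}$$

*Proof.* Let
$$A_x=\frac{(x-y)\cdot(x-z)}{|x-y|^2|x-z|^2},$$
and define $A_y,A_z$ by permuting the variables. Then $|u(x)|^2=\frac1{4\pi^2}\iint A_x\,dy\,dz$. Inserting the Biot–Savart law into (2) gives $k=\frac1{4\pi^2}\iint(A_x+A_y)\,dy\,dz$. These integrals converge absolutely by (1). Symmetrizing in $y$ and $z$,
$$k-\tfrac12|u|^2=\frac1{8\pi^2}\iint(A_x+A_y+A_z)\,dy\,dz.$$
Melnikov's identity [13], which follows from the law of cosines and Heron's formula, states that
$$A_x+A_y+A_z=\frac{2\sin^2\alpha}{|y-z|^2}.$$
This proves the formula for $k$.

Choose $\rho$ with $|\Omega_t\cap B(x,\rho)|=\eta\pi$. Then $\rho^2\ge\eta$ and $\Psi(x)\ge\frac{1-\eta}2\log\rho$. Let $n=\lceil32\rho^2/\eta\rceil\le33\rho^2/\eta$. Divide $B(x,\rho)$ into $n$ concentric annuli of width $\rho/n$, and divide each annulus into four quadrants. Let $m_1,\dots,m_{4n}$ be the areas of the parts of $\Omega_t$ in these cells.

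If $y$ and $z$ lie in the same cell and $|y-z|\ge2\rho/n$, then $\alpha\le\pi/2$ and
$$\tfrac34|y-z|^2\le|y-z|^2-\big(|y-x|-|z-x|\big)^2=2|y-x||z-x|(1-\cos\alpha)\le2\rho^2\sin^2\alpha.$$
By Cauchy–Schwarz,
$$4\pi^2q\ge\frac3{8\rho^2}\sum_jm_j\Big(m_j-\frac{4\pi\rho^2}{n^2}\Big)\ge\frac{3\pi^2}{8\rho^2}\Big(\frac{\eta^2}{4n}-\frac{4\eta\rho^2}{n^2}\Big)\ge\frac{c\eta^3}{\rho^4}.$$
With $Y=\sigma\rho^{-4}$, the left side of (9) is therefore at least
$$\frac{(1-\eta)^2}8(\log\sigma-\log Y)+c\eta^3Y.$$
Minimizing over $Y>0$ proves (9). ∎

## 4. Displacement and swept area

To use Lemma 7 we must control the term $x\wedge u$ in $f$. It can be large when a particle passes a distant clump of vorticity. We show that this effect is small on average in time.

The confinement theorems of [12, 11, 4] bound the outer radius of the support. We need instead to control each particle, starting from any time. The proof uses the familiar device of touching a convex function with a parabola.

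**Lemma 9.** *Let $0<\mu\le\pi$, $\ell\ge8$ and $L\ge5\ell$, and set*
$$\lambda=\mu/\ell,\qquad v_0=\lambda\log(\ell/\lambda)+1/L.$$
*Let $x(t)$ be a particle trajectory and $e$ a unit vector. Suppose that*
$$|\Omega_t\cap\{y:(y-x(s))\cdot e\ge-2L\}|\le\mu\qquad\text{for all }t\ge s.$$
*Then $|(x(t)-x(s))\cdot e|\le5\ell$ for $0\le t-s\le\ell/(C_1v_0)$, where $C_1$ is universal.*

*Proof.* For this proof, choose coordinates with $s=0$, $x(0)=0$ and $e=(1,0)$. Put $\xi(t)=x_1(t)$, $h=\lambda^2$ and $v=C_1v_0$. Note that $\lambda<\frac12$ and $\lambda\le v_0$. Fix a sign $\pm$. For $0\le t\le\ell/v$ define
$$\zeta(t)=\pm(2\ell+vt),\qquad V(p,t)=\frac\lambda2(p-\zeta(t))^2-\int_{\Omega_t}(y_1-p)_+\,dy.$$
The function $V$ is $C^1$, and $V-\lambda p^2/2$ is concave in $p$. Its derivatives are
$$V_p=\lambda(p-\zeta)+|\Omega_t\cap\{y_1>p\}|,\qquad V_t=\mp\lambda v(p-\zeta)-\int_{\Omega_t\cap\{y_1>p\}}u_1\,dy.$$

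By a *minimizer* we mean a minimum point of $V(\cdot,t)$ on the moving lattice $(\xi(t)+h\mathbb Z)\cap[-2L,\infty)$. By hypothesis, $V_p<0$ on $[-2L,\zeta-\ell)$ and $V_p>0$ on $(\zeta,\infty)$. So all minimizers lie in
$$[\zeta-\ell-h,\ \zeta+h]\subset[-5\ell,5\ell].\tag{10}$$

*Step 1: estimates at a minimizer $p$.* Concavity and the inequalities $V(p+h),V(p-h)\ge V(p)$ give
$$|V_p(p,t)|\le\lambda h/2.\tag{11}$$
For $d\in h\mathbb N$ with $d\le L$, the inequality $V(p+d)+V(p-d)\ge2V(p)$ reads
$$\int_{\Omega_t}(d-|y_1-p|)_+\,dy\le\lambda d^2.$$
For $h\le w\le\ell$, apply this with some $d\in[2w,3w]$. For $\ell\le w\le L$, use the hypothesis. We obtain
$$|\Omega_t\cap\{|y_1-p|\le w\}|\le6\lambda\min(w,\ell)\qquad(h\le w\le L).\tag{12}$$
Hence, for every $y\in\mathbb R^2$,
$$\int_{\Omega_t\cap\{|z_1-p|\le2\lambda\}}\frac{dz}{|y-z|}+\int_{\Omega_t\cap\{|z_1-p|>2\lambda\}}\frac{dz}{|z_1-p|}\le Cv_0.$$
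Indeed, the first integral is at most $C\lambda$ by (1) and (12). In the second, the range $|z_1-p|\le L$ contributes at most $C\lambda\log(\ell/\lambda)$ by (12) and a dyadic decomposition. The rest contributes at most $\pi/L$.

Two facts follow.

- **(a)** If $|y_1-p|\le\lambda$, then $|u(y)|\le Cv_0$.
- **(b)** The part of $\Omega_t$ on one side of the line $\{y_1=p\}$ induces a velocity of size at most $Cv_0$ at every point on the other side.

*Step 2: the particle cannot overtake the minimizers.* Call an index $i\in\mathbb Z$ *good* if $\pm i>0$. We claim that every minimizer $\xi(t)+ih$ has a good index, for all $t\in[0,\ell/v]$. This holds at $t=0$ by (10).

Only finitely many indices occur, and the set of times at which a given index is minimizing is closed. If the claim fails, there is therefore a first time $t_*>0$ at which an index $i$ that is not good is minimizing. Some good index $j$ is minimizing along a sequence $t_n\uparrow t_*$, and hence also at $t_*$. Put
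$$p(t)=\xi(t)+ih,\qquad p'(t)=\xi(t)+jh,\qquad F(t)=V(p'(t),t)-V(p(t),t).$$
Then $F(t_n)<0$ for large $n$, and $F(t_*)=0$. Thus $\dot F(t_*)\ge0$.

At time $t_*$, let $g=|p'-p|\in[h,L]$, and let $S$ be the part of $\Omega_{t_*}$ between the lines $y_1=p$ and $y_1=p'$. By (12), $|S|\le6\lambda g$. The velocity induced by $S$ has zero integral over $S$, because the Biot–Savart kernel is odd. Applying (b) at both $p$ and $p'$ gives $|\int_Su_1|\le C\lambda gv_0$. Together with (11), this yields
$$\dot F(t_*)\le-\lambda gv+C\lambda gv_0+\lambda h|\dot\xi|.$$

If $g\ge\lambda$, then $h|\dot\xi|\le\lambda^2\le gv_0$. If $g<\lambda$, then $|\xi-p|<\lambda$, since $\xi$ lies between $p$ and $p'$. In that case (a) gives $h|\dot\xi|\le Cgv_0$. In both cases
$$\dot F(t_*)\le\lambda gv_0(C-C_1)<0$$
if $C_1$ is large enough. This contradiction proves the claim.

By the claim and (10), $\pm\xi(t)\le5\ell$. Both signs are allowed, so the lemma follows. ∎

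The hypothesis of Lemma 9 always holds with $\mu=\pi$. Taking $L=5\ell$, we find that for every trajectory and every $\ell\ge8$,
$$|x(t)-x(s)|\le5\ell\qquad\text{if }|t-s|\le c\,\ell^2/\log\ell.\tag{13}$$
In particular,
$$|x(t)-x(0)|\le C\sqrt{t\log t}\qquad(t\ge2).\tag{14}$$

**Lemma 10 (swept area).** *Let $\ell=\max(8,\sqrt I)$ and $0<\eta<1$. Along every trajectory,*
$$\frac12\int_0^tx\wedge u\,d\tau\le\int_0^t\big(\eta\Psi+C_\eta\ell|u|+C\big)\,d\tau+4\ell\max_{[0,t]}|x|.$$

*Proof.* Put $t_0=0$. Let $t_{n+1}$ be the first time after $t_n$ at which $|x-x(t_n)|=8\ell$, and truncate the last step at time $t$. There are finitely many steps, since $|u|\le1$. Write $x_n=x(t_n)$ and $r_n=|x_n|$. On each step,
$$\int_{t_n}^{t_{n+1}}x\wedge u\,d\tau\le r_n|x_{n+1}-x_n|+8\ell\int_{t_n}^{t_{n+1}}|u|\,d\tau.\tag{15}$$
We estimate the first term on the right, using a constant $A\ge40$ to be chosen.

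On the last step, the term is at most $8\ell\max|x|$. On a step with $r_n<A\ell$, it is at most $A\ell\int_{t_n}^{t_{n+1}}|u|\,d\tau$.

It remains to treat a complete step with $r_n\ge A\ell$. Let $e$ be either of the two unit vectors at angle $\pi/4$ to $x_n$, and let $L=r_n/8\ge5\ell$. The half-plane $\{(y-x_n)\cdot e\ge-2L\}$ lies outside $B(0,r_n/4)$. By conservation of impulse and Chebyshev's inequality, Lemma 9 applies with $\mu=16\pi\ell^2/r_n^2$. For these parameters,
$$v_0\le\frac C{r_n}\Big(1+\frac{\log r_n}A\Big).$$
The two vectors $e$ are orthogonal and $5\sqrt2<8$. Hence $t_{n+1}-t_n\ge\ell/(C_1v_0)$, and so
$$r_n|x_{n+1}-x_n|=8\ell r_n\le C\Big(1+\frac{\log r_n}A\Big)(t_{n+1}-t_n).$$

At all times, at least three quarters of the patch lies in $B(0,2\ell)$. During the step, the particle is at distance at least $r_n/2$ from this disc. Thus $\Psi\ge\frac38\log(r_n/2)\ge\frac14\log r_n$ along the step. If $A$ is a large multiple of $1/\eta$, it follows that
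$$r_n|x_{n+1}-x_n|\le\int_{t_n}^{t_{n+1}}(C+2\eta\Psi)\,d\tau.$$
Summing (15) over $n$ proves the lemma. ∎

## 5. Proofs of Theorems 1 and 2

**Proposition 11 (a fast particle).** *For every patch, every $0<\eta<1$ and every $\sigma\ge1$,*
$$\liminf_{t\to\infty}\frac{\max K(\cdot,t)}t\ge\frac1\sigma\Big[\frac{(1-\eta)^2}8\log\sigma-\frac E2-C_\eta\Big(1+\frac I\sigma\Big)\Big].$$

*Proof.* Since $k=\frac12|u|^2+q\ge0$,
$$f+\sigma k\ge\Psi-\tfrac14-\tfrac12x\wedge u+\tfrac\sigma2|u|^2+\sigma q.$$
Integrate this along the trajectory of $a\in\partial\Omega_0$ and apply Lemma 10. By (14), the last term in that lemma is $o(t)$, uniformly in $a$. Also
$$C_\eta\ell|u|\le\frac\sigma2|u|^2+\frac{C_\eta^2\ell^2}{2\sigma},\qquad\ell^2\le128\,I.$$
Using (9) and enlarging $C_\eta$, we obtain
$$\int_0^t(f+\sigma k)(X_\tau a,\tau)\,d\tau\ge\Big[\frac{(1-\eta)^2}8\log\sigma-C_\eta\Big(1+\frac I\sigma\Big)\Big]t-o(t).$$
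For the particle given by Lemma 7, $\int_0^tf\,d\tau\le(E/2+2)t+C(\Omega_0)$. Subtract this and divide by $\sigma t$. ∎

**Proposition 12 (a slow particle).** *If $\sqrt I\ge48$, then*
$$\limsup_{t\to\infty}\frac{\min K(\cdot,t)}t\le C_2\frac{\log I}I.$$

*Proof.* By (13) with $\ell=\sqrt I/6$, no particle moves more than $\frac56\sqrt I$ in a time interval of length $T=cI/\log I$. Let $s\le t\le s+T$, and write $X_sb_s=R(s)e$. The radial outer ray of $b_s$ lies in $\{x\cdot e\ge\sqrt I\}$. Its image at time $t$ therefore lies in $\{x\cdot e>0\}$.

Choose $a'\in\partial\Omega_0$ so that $X_ta'$ minimizes $x\cdot e$ on $\overline{\Omega_t}$. The centroid is $0$, so the outer ray of $a'$ in direction $-e$ lies in $\{x\cdot e<0\}$. The disjoint case of Lemma 6 gives
$$|K(a',t)-K(b_s,s)|\le4\pi.$$
The equal-time case gives $|K(b_t,t)-K(a',t)|\le4\pi$. Summing over steps of length at most $T$,
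$$K(b_t,t)\le\max K_0+8\pi(1+t/T).\qquad∎$$

**Proof of Theorem 1.** Since $\kappa<\frac14$, we can choose $\eta\in(0,1)$ so that
$$\nu=\frac{(1-\eta)^2}8-\frac\kappa2>0.$$
Apply Proposition 11 with $\sigma=\nu I/(2C_2+2)$. For $I$ large in terms of $\kappa$, we have $\sigma\ge1$ and
$$\liminf_{t\to\infty}\frac{\max K(\cdot,t)}t\ge\frac{\nu\log I-C_\kappa}\sigma\ge(C_2+1)\frac{\log I}I.$$
Proposition 12, inequality (6) and the bound $|u|\le1$ now give $\Lambda\ge(\log I)/I$. ∎

**Proof of Theorem 2.** In this proof the area and centroid are arbitrary. Let
$$\mathcal G=\{\Omega:\ I>I_{1/8},\ E<\tfrac18\log I\}.$$
By Theorem 1, $\Lambda>0$ on $\mathcal G$.

*Density.* Given a patch $\Omega$, add a disc of area $1/M$ at distance $M$ from it. As $M\to\infty$, the union has $I\ge c(\Omega)M$ and $E=E(\Omega)+o(1)$. So it satisfies both strict inequalities for large $M$.

Fix such an $M$. Join the two pieces by a thin corridor along a shortest segment between them, and round the corners. The result is a patch. As the added area tends to zero, its values of $I$ and $E$ converge to those of the union. This gives elements of $\mathcal G$ arbitrarily close to $\Omega$.

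*Openness.* The functionals $I$ and $E$ are not $L^1$-continuous, so an argument is needed. Let $\Omega\in\mathcal G$ and $|\Omega_n\triangle\Omega|\to0$. Let $Z_n=|x-y|/r_{\Omega_n}$, where $x$ and $y$ are independent and uniformly distributed in $\Omega_n$. Then $\mathbb EZ_n^2=2I(\Omega_n)$ and $\mathbb E\log Z_n=E(\Omega_n)$.

Fix $M>\operatorname{diam}\Omega/r_\Omega$. By $L^1$ convergence and the local integrability of the logarithm,
$$p_n:=\mathbb P(Z_n>M)\to0,\qquad\mathbb E\min(Z_n,M)^2\to2I(\Omega),\qquad\mathbb E\log\min(Z_n,M)\to E(\Omega).$$
In particular, $\liminf I(\Omega_n)\ge I(\Omega)>I_{1/8}$. By Jensen's inequality,
$$\mathbb E\log_+\frac{Z_n}M\le\frac{p_n}2\log\frac{2I(\Omega_n)}{p_nM^2}=\frac{p_n}2\log I(\Omega_n)+o(1),$$
where the middle expression is read as $0$ if $p_n=0$. Hence
$$\tfrac18\log I(\Omega_n)-E(\Omega_n)\ge\Big(\frac18-\frac{p_n}2\Big)\log I(\Omega_n)-E(\Omega)-o(1).$$
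The right side is positive for large $n$, so $\Omega_n\in\mathcal G$ for large $n$. ∎

## 6. Patches near the disc

We now prove Theorem 3. If no symmetry is assumed, set $m=2$. If there is a symmetry, it persists by uniqueness. We may assume $\varepsilon\le\delta\le1$, since otherwise the claimed lower bound is negative.

Let $D$ be the unit disc and let $w=\mathbf 1_{\Omega_t}-\mathbf 1_D$. Since $w$ has the sign of $|x|^2-1$, the conservation laws give
$$\int w=0,\qquad\int xw=0,\qquad\int\big||x|^2-1\big|\,|w|=\pi\delta.\tag{16}$$
The last identity underlies the stability theorem of Sideris and Vega [14].

In polar coordinates, put $h_\pm(\theta)=\int_0^\infty w_\pm\,r\,dr$, and let $h=h_+-h_-$ and $H=h_++h_-$. Rearrangement in the variable $r^2-1$ gives $h_\pm^2\le\int_0^\infty|r^2-1|\,w_\pm\,r\,dr$. Therefore
$$\|h\|_{L^2(d\theta)}^2\le\pi\delta,\qquad\|H\|_{L^2(d\theta)}^2\le2\pi\delta,\qquad\|w\|_{L^1}\le2\pi\sqrt\delta.\tag{17}$$

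A star denotes a quantity associated with $D$. Thus $\psi_*=(r^2-1)/4$ for $r\le1$, and $\psi_*=\frac12\log r$ for $r\ge1$. The field $u_*$ is azimuthal, and $|u_*|\le\frac12$. With $z=\min(1,r^{-2})$, formula (2) gives
$$k_*=\frac z4,\qquad f_*=\frac{z-1-\log z}4\ge\frac{(1-z)^2}8.\tag{18}$$

**Step 1: the conserved quantities bound $R(t)$ from below.** Expanding the energy about $D$,
$$\pi\varepsilon=4\int\psi_*w-\frac Q\pi,\qquad Q=-\iint\log|x-y|\,w(x)w(y)\,dx\,dy.\tag{19}$$
We claim that, with $\hat h_n=\int_0^{2\pi}he^{in\theta}\,d\theta$,
$$Q=\sum_{n\ge1}\frac{|\hat h_n|^2}n+O(\delta^{5/4}).\tag{20}$$
The sum is exactly the value of $Q$ when $x,y$ in the kernel are replaced by $\hat x=x/|x|$ and $\hat y=y/|y|$. To estimate the effect of this replacement, take $\tau=\delta^{1/4}$ and write
$$-\log d=-\log\max(d,\tau)+\log_+(\tau/d).$$

The first kernel is $\tau^{-1}$-Lipschitz. By (16) and (17), the replacement changes its contribution by at most $C\delta^{3/2}/\tau$.

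For the second kernel, pairs with $\min(|x|,|y|)<\frac12$ contribute at most $C\delta\tau^2$, by (16). All other pairs satisfy $|x-y|\ge\frac12|\hat x-\hat y|$. By Young's inequality, they contribute at most
$$\iint\log_+\frac{2\tau}{|e^{i\theta}-e^{i\theta'}|}\,H(\theta)H(\theta')\,d\theta\,d\theta'\le C\tau\delta.$$
The same bound holds for the whole contribution of the second kernel after the replacement. This proves (20).

By Parseval's identity and (17), $\sum_{n\ge1}|\hat h_n|^2\le\pi^2\delta$. By (16), $|\hat h_1|=|\int(\hat x-x)w|\le\pi\delta$. Under $m$-fold symmetry, $\hat h_n=0$ for $1\le n<m$. In all cases,
$$Q\le\frac{\pi^2\delta}m+C\delta^{5/4}.$$
Next, $R(t)\ge1$ and $\log r^2\ge(r^2-1)/R(t)^2$ for $1\le r\le R(t)$. Hence $4\int\psi_*w\ge\pi\delta/R(t)^2$. Substituting into (19), we obtain for all $t$
$$R(t)^{-2}\le z_0:=\frac\varepsilon\delta+\frac1m+C\delta^{1/4}.\tag{21}$$

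**Step 2: pointwise estimates.** We show that for all $x$ and $t$,
$$|u-u_*|\le\frac{C\delta^{1/4}}{1+|x|},\qquad|k-k_*|\le C\delta^{1/4},\qquad f\ge f_*-C\delta^{1/4}.\tag{22}$$

By (1) and (17), $|u-u_*|\le C\delta^{1/4}$. Let $|x|\ge4$. The part of $w$ in $B(0,|x|/2)$ contributes at most $C\sqrt\delta/|x|$ to $u-u_*$. The remaining part is carried by a set of area at most $C\delta/|x|^2$, so by (1) it obeys the same bound. This proves the first estimate.

The second follows from (1), (2) and the identity $\mathbf 1_{\Omega_t}u-\mathbf 1_Du_*=\mathbf 1_{\Omega_t}(u-u_*)+wu_*$.

For the third, it remains to bound $\psi-\psi_*$ from below. Since $\int w=0$,
$$2\pi(\psi-\psi_*)(x)=\int\log\frac{|x-y|}{1+|x|}\,w(y)\,dy.$$
On $D$, both factors are nonpositive. Outside $D$ we have $w\ge0$, and the logarithm is at least $-|y|-|x-y|^{-1}$, because $1+|x|\le(1+|y|)(1+|x-y|)$. By (1), (16) and (17), the integral is at least $-C\delta^{1/4}$. This proves (22).

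**Step 3: a fast particle.** By (8), (18) and (22),
$$\bar f=\bar k-\tfrac14+\tfrac\varepsilon2\le C\delta^{1/4}.$$
Along the trajectory given by Lemma 7, (18) and (22) therefore imply
$$\int_0^t(1-z)^2\,d\tau\le C\delta^{1/4}t+C(\Omega_0).$$
Since $k\ge z/4-C\delta^{1/4}$, Cauchy–Schwarz gives
$$\liminf_{t\to\infty}\frac{\max K(\cdot,t)}t\ge\frac14-C\delta^{1/8}.\tag{23}$$

**Step 4: a slow particle.** Let $T=\delta^{-1/8}$. By (22), the distance of any particle from the origin changes by at most $C\delta^{1/8}$ in time $T$. The function $k_*$ is Lipschitz and nonincreasing in $r$. By (21) and (22), a particle with $|x(s)|\ge R(s)$ therefore has $k\le z_0/4+C\delta^{1/8}$ throughout $[s,s+T]$.

Apply Lemma 6 to the radial outer rays of $b_s$ and $b_t$. For $s\le t\le s+T$, it gives
$$K(b_t,t)-K(b_s,s)\le4\pi+\Big(\frac{z_0}4+C\delta^{1/8}\Big)(t-s).$$
Summing over steps of length at most $T$,
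$$\limsup_{t\to\infty}\frac{\min K(\cdot,t)}t\le\frac{z_0}4+C\delta^{1/8}.\tag{24}$$

Finally, insert (23), (24) and $\|u\|_\infty\le\frac12+C\delta^{1/4}$ into (6). We get $\Lambda\ge1-z_0-C\delta^{1/8}$. By the definition of $z_0$, this is Theorem 3. ∎

**Proof of Corollary 4.** Fix a nonzero $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le\eta/2$. Since $\log(1+s)<s$ for $s>0$,
$$\kappa_0:=\frac{\int_{-1}^1\int_0^{\chi(p)}\log(1+s)\,ds\,dp}{\int_{-1}^1\int_0^{\chi(p)}s\,ds\,dp}<1.$$
Choose $m$ with $1-\frac1m>\kappa_0$. For small $\tau>0$, put
$$F_\tau(\theta)=\sum_{j\in\mathbb Z}\chi\Big(\frac{\theta-2\pi j/m}\tau\Big)-c_\tau,\qquad\rho_\tau=\sqrt{1+F_\tau},$$
where the constant $c_\tau=O(\tau)$ makes the mean of $F_\tau$ zero. The patch $\{r<\rho_\tau(\theta)\}$ has area $\pi$ and is $m$-fold symmetric. For small $\tau$ it satisfies $\|\rho_\tau-1\|_\infty<\eta$.

As $\tau\to0$ with $m$ and $\chi$ fixed, the substitution $s=r^2-1$ gives
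$$\pi\delta=\frac{m\tau}2\int_{-1}^1\!\int_0^{\chi(p)}s\,ds\,dp+O(\tau^2),$$
$$4\int\psi_*w=\frac{m\tau}2\int_{-1}^1\!\int_0^{\chi(p)}\log(1+s)\,ds\,dp+O(\tau^2).$$
By (20), $Q\ge-C\delta^{5/4}$. Hence $\delta\to0$ and, by (19), $\limsup_{\tau\to0}\varepsilon/\delta\le\kappa_0<1-\frac1m$. Theorem 3 gives $\Lambda>0$ for all small $\tau$. ∎

**Remark.** None of these proofs requires the diameter of the patch to grow. Arbitrarily large diameter growth in finite time was recently obtained in [7], where the existence of a patch with diameter tending to infinity is listed as open.
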